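# Global stability of subsonic Chaplygin flows past a convex body and two-dimensional quasilinear wave equations with null conditions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every steady subsonic potential flow of the planar Chaplygin gas past a strictly convex body, with zero circulation, is asymptotically stable under small, compactly supported, irrotational perturbations. Neither symmetry nor a small Mach number is assumed. The proof rests on a global existence theorem for two-dimensional systems of quasilinear wave equations with null conditions and Neumann boundary conditions. Their linear part may have large variable coefficients, and its only spectral hypothesis is a polynomial resolvent bound at high frequencies.

*Keywords:* quasilinear wave equations; exterior domain; null condition; Chaplygin gas; subsonic flow; global existence.

## 1 Introduction

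Null conditions give global existence of small solutions to nonlinear wave equations. This was proved by Christodoulou [4] and Klainerman [15] in three space dimensions, by Alinhac [1] in two, and by Luli, Yang and Yu [18] and Zha [28] in one. Zha [29] then treated the initial-boundary value problem on a half-line. He named the Chaplygin gas and timelike minimal surfaces among the models, and singled out the exterior domain version of Alinhac's theorem as an open problem.

Hou, Yin and Yuan [11] solved that problem for the Dirichlet condition outside a star-shaped obstacle. They studied the Neumann condition, with and without null conditions, in [12]; further lifespan results are in [6, 10]. The linear part in these works is the flat wave operator. For a gas, this corresponds to a perturbation of a state of rest.

The classical exterior problem of gas dynamics concerns a gas streaming past a body. Steady subsonic flows of this kind were constructed in the 1950s [2, 8]. The equation for their perturbations has variable coefficients that are not small. In three dimensions, null conditions on variable backgrounds are treated in [27, 5], among others. In two dimensions waves decay only like $t^{-1/2}$, and the energy does not control the solution locally. The closest result we know there is the codimension one stability of the catenoid under rotational symmetry [7]. We know of no earlier global stability theorem for a nonconstant steady flow of an inviscid compressible gas past a body. The purpose of this paper is to prove one.

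The results are stated below. Section 2 collects the tools. Section 3 proves the general existence theorem, and Section 4 applies it to steady flows.

### 1.1 Main results

Let $\mathcal O\subset\mathbb R^2$ be a bounded smooth open set such that $\Omega=\mathbb R^2\setminus\overline{\mathcal O}$ is connected. Let $\nu$ be the unit normal pointing into $\Omega$. We write $c\in S^{-k}$ if $c\in C^\infty(\overline\Omega)$ and $|\nabla^lc|\le C_l\langle x\rangle^{-k-l}$ for all $l$. Initial data are called *compatible* if they are smooth and satisfy the compatibility conditions of all orders.

The Chaplygin gas has pressure $-1/\rho$ and sound speed $1/\rho$. Its motion is governed by
$$\rho_t+\operatorname{div}(\rho v)=0,\qquad v_t+v\cdot\nabla v=\tfrac12\nabla\rho^{-2},\qquad v\cdot\nu|_{\partial\Omega}=0.\tag{1.1}$$
In a steady irrotational flow, $\rho^{-2}-|v|^2$ is constant. The flow is subsonic when this constant is positive, and we then scale it to $1$. A *steady subsonic flow without circulation* is thus a pair $\rho_*=(1+|\nabla\varphi|^2)^{-1/2}$, $v_*=\nabla\varphi$, where $\varphi\in C^\infty(\overline\Omega)$ satisfies
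$$\operatorname{div}\frac{\nabla\varphi}{\sqrt{1+|\nabla\varphi|^2}}=0,\qquad \partial_\nu\varphi|_{\partial\Omega}=0,\qquad \nabla\varphi-b\in S^{-2}\tag{1.2}$$
for some $b\in\mathbb R^2$. See [2, 8] for existence and behavior at infinity. The Mach number at infinity is $|b|/\sqrt{1+|b|^2}$.

**Theorem 1.1.** *Let $\mathcal O$ be convex, with boundary of positive curvature. Let $\varphi$ be any solution of (1.2), with $b$ of any size. There is an integer $N$ such that for every $R>0$ there are $\varepsilon_0,C>0$ with the following property. Suppose that $(\rho_0,v_0)$ is compatible, equals $(\rho_*,v_*)$ for $|x|\ge R$, and satisfies*
$$\operatorname{curl}v_0=0,\qquad \varepsilon:=\|(\rho_0-\rho_*,v_0-v_*)\|_{H^N(\Omega)}\le\varepsilon_0 .$$
*Then (1.1) has a unique global smooth solution with these data, and*
$$\|(\rho-\rho_*,v-v_*)(t)\|_{L^\infty(\Omega)}\le C\varepsilon\langle t\rangle^{-1/2}.$$
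*On each bounded set the difference is $O(\varepsilon\langle t\rangle^{-9/8})$.*

We deduce this from a theorem on wave systems. Let
$$P=-a_0^{-1}\partial_i(a^{ij}\partial_j),\qquad B=\nu_ia^{ij}\partial_j ,$$
where $a_0(x)>0$ and $(a^{ij}(x))$ is symmetric and positive definite. Latin indices run over $1,2$, Greek indices over $0,1,2$, and $\partial=(\partial_t,\nabla)$. For $u$ with values in $\mathbb R^n$, consider
$$\begin{cases}u_{tt}+Pu=F:=h^{\alpha\beta}(x,\partial u)\partial_\alpha\partial_\beta u+f(x,\partial u),\\ Bu|_{\partial\Omega}=0,\qquad (u,u_t)|_{t=0}=(u_0,u_1).\end{cases}\tag{1.3}$$
Here $h^{\alpha\beta}=h^{\beta\alpha}$ are symmetric $n\times n$ matrices. The functions $h(x,p)$ and $f(x,p)$ are smooth for small $p$, with $h=O(|p|)$ and $f=O(|p|^2)$. We make four assumptions.

**(H1)** $a_0-1$ and $a^{ij}-\delta^{ij}$ belong to $S^{-2}$. There are smooth $h_\infty(p)$, $f_\infty(p)$ such that $h-h_\infty$, $f-f_\infty$ and their $p$-derivatives belong to $S^{-2}$, uniformly for small $p$.

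**(H2)** The quadratic and cubic null conditions hold at infinity: for $\xi=(-1,\omega)$, $|\omega|=1$, and $Y\in\mathbb R^n$,
$$h_\infty^{\alpha\beta}(\xi\otimes Y)\xi_\alpha\xi_\beta=O(|Y|^3),\qquad f_\infty(\xi\otimes Y)=O(|Y|^4).$$

**(H3)** On $\partial\Omega$, $\nu_ih^{i\beta}(x,p)p'_\beta=0$ whenever $\nu_ia^{ij}p_j=\nu_ia^{ij}p'_j=0$.

**(H4)** Realize $P$ as a self-adjoint operator in $L^2(\Omega,a_0dx)$ with boundary condition $Bu=0$. Then, for some $C,M_0,\lambda_0$,
$$\|\langle x\rangle^{-3/4}(P-\lambda^2)^{-1}\langle x\rangle^{-3/4}\|_{L^2\to L^2}\le C|\lambda|^{M_0}\qquad(|\operatorname{Re}\lambda|\ge\lambda_0,\ 0<\operatorname{Im}\lambda\le1).$$

Condition (H3) is the usual admissibility condition for the Neumann problem, as in [17].

**Theorem 1.2.** *Assume (H1)–(H4). There is an integer $N$ such that for every $R>0$ there are $\varepsilon_0,C>0$ with the following property. If $(u_0,u_1)$ is compatible, vanishes for $|x|\ge R$, and satisfies $\|u_0\|_{H^{N+1}}+\|u_1\|_{H^N}\le\varepsilon\le\varepsilon_0$, then (1.3) has a unique global smooth solution, and*
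$$|\partial u(t,x)|\le C\varepsilon\langle t\rangle^{-1/2}\langle t-|x|\rangle^{-5/8}.\tag{1.4}$$
*Moreover, $\|\partial(u-u^+)(t)\|_{L^2(\Omega)}\to0$ for some finite energy free wave $u^+$ on $\mathbb R^{1+2}$.*

For $P=-\Delta$, (H4) holds outside every nontrapping obstacle (Remark 2.6). For scalar equations with this flat linear part, the theorem overlaps with the setting of [12]. We do not treat flows with circulation or perturbations with vorticity.

As in [29], the proof couples a high order energy with a more heavily weighted low order energy. Because constants satisfy the Neumann condition, we can state every linear estimate in terms of derivatives alone. In this form the estimates are uniform down to zero frequency for every $P$ satisfying (H1). The zero frequency estimate gives local decay close to $t^{-1}$. At low order, this is enough to treat the obstacle and the variable coefficients as sources for the flat equation. For steady flows, (H4) follows from the nonpositive curvature of the minimal graph of $\varphi$.

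We borrow several ideas:

- the ghost weight of [1];
- the identities of Klainerman and Sideris [16];
- the space-time estimates and cut-off vector fields of [14, 20];
- the combination of scaling with elliptic estimates in [21];
- the use of a local energy estimate that loses derivatives, as in [20, 5].

## 2 Preliminaries

### 2.1 Notations

By scaling, assume $\overline{\mathcal O}\subset\{|x|<1\}$. Let $(r,\theta)$ be polar coordinates, $\omega=x/r$ and $\Omega_2=\Omega\cap\{r<2\}$. Put
$$\Box=\partial_t^2-\Delta,\quad \Box_P=\partial_t^2+P,\quad q=r-t,\quad \Phi=\langle t\rangle^{-1/2}\langle q\rangle^{-5/8},\quad s=\tfrac34,\quad\kappa=\tfrac1{24}.$$
We write $\|\cdot\|$ for the spatial $L^2$ norm. The norm of $L^2_\sigma$ is $\|v\|_\sigma=\|\langle x\rangle^\sigma v\|$, and $\|v\|_{l,\sigma}=\sum_{j\le l}\|\nabla^jv\|_\sigma$.

At time $t$, let
$$V=\Omega\cap\{r\le(t+6)/2\},\qquad V'=\Omega\cap\{r\le2(t+6)/3\},\qquad W=\Omega\setminus V .$$
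On $V'$ we have $\langle q\rangle\approx\langle t\rangle$. The propagation speed of $\Box_P$ is $1+O(r^{-2})$, so our solutions vanish for $r\ge t+R_1$, with a fixed $R_1\ge3$. On their support $\langle q\rangle\lesssim\langle t\rangle$, and $r\approx\langle t\rangle$ in $W$.

Fix a smooth $\chi(r)$ with $0\le\chi\le1$, equal to $0$ for $r\le1$ and to $1$ for $r\ge2$. The fields
$$\partial_t,\qquad Z_1=\chi\partial_\theta,\qquad Z_2=t\partial_t+\chi r\partial_r$$
preserve the boundary condition. Let $Z^J$ be a product of $|J|$ of the fields $Z_1,Z_2$. The *order* of $\Gamma=\partial^IZ^J$ is $|I|+D|J|$, where the integer $D\ge2$ is chosen in Section 3. Define
$$|v|_{m,k}=\sum_{|I|+D|J|\le m,\ |J|\le k}|\partial^IZ^Jv| .$$
We omit $k$ when $|J|$ is unrestricted. Each $[\partial,Z_i]$ is a combination of derivatives with coefficients in $S^0$. Hence $|\partial v|_{m,k}\approx\sum|\partial\Gamma v|$, summed over the same operators.

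With the good derivatives $\bar\partial_j=\partial_j+\omega_j\partial_t$, set
$$[v]_{m,k}=\sum|\bar\partial\Gamma v|\ \text{ in }W,\qquad [v]_{m,k}=|\partial v|_{m,k}\ \text{ in }V .$$

Both $[\Box_P,Z_1]$ and $[\Box_P,Z_2]-2\Box_P$ are combinations of first and second spatial derivatives with coefficients in $S^{-2}$. Therefore $\Box_Pu=F$ implies
$$\Box_PZ^Ju=Z^JF+\sum_{|J'|<|J|}c_{JJ'}Z^{J'}F+C_J,\qquad |\partial^IC_J|\lesssim\langle x\rangle^{-2}|\partial u|_{|I|+D(|J|-1)+1,\,|J|-1},\tag{2.1}$$
with $C_J=0$ if $|J|=0$. In particular, if $\Gamma$ has order at most $m$, then
$$|\Box\Gamma u|\lesssim|F|_m+\langle x\rangle^{-2}|\partial u|_{m+1}.\tag{2.2}$$

We extend a function $v$ on $\Omega$ to a function $\tilde v$ on $\mathbb R^2$ as follows. Subtract its mean over the connected set $\Omega_2$, apply a fixed Sobolev extension operator for $\Omega_2$ to define it in $\mathcal O$, and add the mean back. Poincaré's inequality gives
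$$\|\tilde v\|_{H^l(\mathcal O)}\lesssim\|v\|_{H^l(\Omega_2)},\qquad\|\nabla\tilde v\|_{H^l(\mathcal O)}\lesssim\|\nabla v\|_{H^l(\Omega_2)}.\tag{2.3}$$

### 2.2 Pointwise estimates

Below, $\varepsilon_1$ is a sufficiently small number.

**Lemma 2.1.** *If $|\partial u|_{m+1}$ is small, then*
$$|F|_m\lesssim|\partial u|_{m+1}\big([u]_{m+1}+|\partial u|_{m+1}^3+\langle t\rangle^{-2}|\partial u|_{m+1}\big).\tag{2.4}$$
*Suppose instead that $|\partial u|_{m'}\lesssim\varepsilon_1\Phi$ and $[u]_{m'}\lesssim\varepsilon_1\langle t\rangle^{-1}$, where $m'=\lfloor m/2\rfloor+1$. If $\Gamma=\partial^IZ^J$ has order at most $m$ and $|J|\le k$, then*
$$|\Gamma F-h^{\alpha\beta}\partial_\alpha\partial_\beta\Gamma u|+|F|_{m-1,k}\lesssim\varepsilon_1\big(\langle t\rangle^{-1}|\partial u|_{m,k}+\Phi[u]_{m,k}\big).\tag{2.5}$$

*Proof.* In $V$ both bounds follow from the chain and product rules.

In $W$, split $F$ into the quadratic and cubic Taylor terms at infinity, a quartic remainder, and terms that are at least quadratic with coefficients in $S^{-2}$. After polarization, (H2) says that the quadratic and cubic terms are multilinear null forms. Applying a translation, the rotation or the scaling field to such a form produces forms of the same kind [9, §6.6]. With $\xi=(-1,\omega)$ we have
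$$\partial_\alpha w=-\xi_\alpha w_t+O(|\bar\partial w|),\qquad\partial_\alpha\partial_\beta w=\xi_\alpha\xi_\beta w_{tt}+O(|\bar\partial\partial w|).\tag{2.6}$$
So each null form is bounded by products containing a good derivative. This proves (2.4).

For (2.5), the order is additive, so at most one factor in each product receives an operator of order above $m/2$. In the terms on the left of (2.5), the factor $\partial^2u$ receives order at most $m-1$. Use (2.6) for the quadratic null forms, and $\Phi^2+\langle x\rangle^{-2}\Phi\lesssim\langle t\rangle^{-1}$ for all other terms. ∎

**Lemma 2.2.** *For smooth $v$, put $Y=|\partial v|_D+r|\Box v|$. Then*
$$\langle q\rangle|\partial v_t|\lesssim Y\ \text{ in }\Omega,\qquad\langle q\rangle|\partial^2v|+r|\partial_r\bar\partial v|\lesssim Y\ \text{ in }W.\tag{2.7}$$

*Proof.* Note that $|\partial^2v|\lesssim Y$. For $r\le2$, use $t\partial v_t=\partial Z_2v+O(|\partial v|_1)$.

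For $r\ge2$, differentiate $Z_2v$ in $t$ and in $r$, and write $\Box$ in polar coordinates. This gives
$$tv_{tt}+rv_{tr}=O(Y),\qquad tv_{tr}+rv_{rr}=O(Y),\qquad r(v_{tt}-v_{rr})=O(Y).$$
Elimination yields
$$(t-r)v_{tt}=O(Y),\qquad(t+r)(v_{tr}+v_{tt})=O(Y),\qquad r(v_{tr}+v_{rr})=O(Y).$$
Also $\partial_\theta\partial v=O(Y)$ and $tr^{-1}v_{t\theta}=r^{-1}\partial_\theta Z_2v-\partial_rZ_1v=O(Y)$. These relations prove (2.7), since $\langle q\rangle\lesssim r$ in $W$ and $\bar\partial=\omega(\partial_t+\partial_r)+\omega^\perp r^{-1}\partial_\theta$. ∎

**Lemma 2.3.** *Let $u$ solve (1.3), and let $0\le\eta\le1/100$. If $|\partial u|_{m+D+1}\lesssim\varepsilon_1\langle t\rangle^\eta\Phi$, then*
$$[u]_m\lesssim\varepsilon_1\langle t\rangle^{3\eta-1}\langle q\rangle\Phi .$$

*Proof.* This is immediate in $V$. In $W$, (2.2) and (2.7) give, for $l\le m+1$,
$$[u]_l\lesssim\int_r^{t+R_1}\big(\varepsilon_1\langle t\rangle^{\eta-1}\Phi+|F|_l\big)\,dr',\qquad\text{where}\quad\int_r^{t+R_1}\Phi\,dr'\lesssim\langle q\rangle\Phi .$$
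The crude bound $|F|_{m+1}\lesssim\varepsilon_1^2\langle t\rangle^{2\eta}\Phi^2$ first gives $[u]_{m+1}\lesssim\varepsilon_1\langle t\rangle^{2\eta-1}$. Then (2.4) gives $|F|_m\lesssim\varepsilon_1^2\langle t\rangle^{3\eta-1}\Phi$. Now apply the integral inequality with $l=m$. ∎

**Lemma 2.4.** *Let $w$ be smooth with bounded support in $[0,T]\times\overline\Omega$, $T\ge1$. Suppose that $|w|\le\Phi$, and that $|Xw|\le\langle t\rangle^2\Phi$ for every product $X$ of at most $L$ of the fields $\partial_\alpha,Z_i$. Then $|Xw|\le C_L\langle t\rangle^{2l/L}\Phi$ for every product of $l\le L$ fields.*

*Proof.* Let $\mu_l$ be the supremum of $|Xw|/(\langle t\rangle^{2l/L}\Phi)$ over products of at most $l$ fields.

For each $Z\in\{\partial_t,Z_1,Z_2\}$, every point is an endpoint of a flow segment of fixed parameter length inside $[0,T]\times\overline\Omega$; for $Z_2$, flow backward. Along these segments $\langle t\rangle$ and $\langle q\rangle$ change by bounded factors. On a subsegment of length $\ell$, Taylor's formula gives
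$$|Zg|\lesssim\ell^{-1}\sup|g|+\ell\sup|Z^2g| .$$
The interior cone condition gives the analogous inequality for $\nabla g$.

Taking $\ell=c\langle t\rangle^{-2/L}$, we get $\mu_l\lesssim c^{-1}\mu_{l-1}+c\mu_{l+1}$ for all small $c>0$. By induction, $\mu_l\le c\mu_{l+1}+C_c\mu_0$ for all small $c$. Hence $\mu_l\lesssim\mu_0+\mu_L\le2$. ∎

### 2.3 Stationary estimates

If $Bv=0$, then for all $l\ge0$ and $\sigma\in\mathbb R$,
$$\|\nabla^2v\|_{l,\sigma}\lesssim\|Pv\|_{l,\sigma}+\|\nabla v\|_{\sigma-1}.\tag{2.8}$$
For $l=0$, apply local elliptic estimates to $v$ minus its mean, near the boundary and on rescaled dyadic annuli. For larger $l$, also use unit discs, subtracting an affine function on each.

We need the Stein–Weiss inequality [25]. It says that the kernel $|x|^{-\sigma}|x-y|^{-c}|y|^{-\sigma'}$ defines a bounded operator on $L^2(\mathbb R^2)$ if $0<\sigma,\sigma'<1$ and $\sigma+\sigma'+c=2$.

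The free resolvent $R_0(\lambda)=(-\Delta-\lambda^2)^{-1}$ has kernel $\frac i4H_0^{(1)}(\lambda|x-y|)$. For $\operatorname{Im}\lambda>0$, the kernels of $\lambda R_0$ and $\nabla R_0$ are therefore $O(|x-y|^{-1}+|\lambda|^{1/2}|x-y|^{-1/2})$. It follows that, on $\mathbb R^2$,
$$\|\nabla\Delta^{-1}g\|_{\kappa-1}\lesssim\|g\|_\kappa,\qquad\|\lambda R_0g\|_{-s}+\|\nabla R_0g\|_{-s}\lesssim\langle\lambda\rangle^{1/2}\|g\|_s .\tag{2.9}$$

We also use the classical limiting absorption principle. Under (H1), the operator $\langle x\rangle^{-s}(P-z)^{-1}\langle x\rangle^{-s}$ is uniformly bounded on $L^2$ when $\operatorname{Im}z\neq0$ and $\operatorname{Re}z$ lies in a compact subset of $(0,\infty)$. See [22]; conjugation by $a_0^{1/2}$ turns $P$ into a divergence form operator with short range coefficients and a Robin condition.

**Lemma 2.5.** *Let $v\in H^2(\Omega)$ and $Bv=0$. If $v$ has bounded support, then*
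$$\|\nabla v\|_{\kappa-1}\lesssim\|Pv\|_\kappa .\tag{2.10}$$
*There is an integer $M\ge0$ such that, without the support condition,*
$$\|\lambda v\|_{-s}+\|\nabla v\|_{-s}\lesssim\langle\lambda\rangle^M\|(P-\lambda^2)v\|_s\qquad(0<\operatorname{Im}\lambda\le1).\tag{2.11}$$

*Proof. Step 1: a Liouville property.* Suppose that $Pw=0$, $Bw=0$ and $\nabla w,\nabla^2w\in L^2_{-\sigma}$, with $0<\sigma<1$. We show that $w$ is constant.

By (H1), $g=\Delta\tilde w$ lies in $L^2_{2-\sigma}\subset L^1$. The components of $\nabla\tilde w-\nabla\Delta^{-1}g$ are harmonic. They lie in $L^2_{-\sigma_1}$ with $\sigma_1=\max(\sigma,1-\kappa)<1$, so they vanish by the mean value property.

Let $c=\int g$. Subtract from $g$ a radial bump function of integral $c$, and call the result $g_0$. Then $\hat g_0\in H^{2-\sigma}$ is Hölder continuous and vanishes at the origin, so $\nabla\Delta^{-1}g_0\in L^2$. Thus $\nabla w-cx/(2\pi r^2)$ is square integrable near infinity.

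Put $\zeta_\ell=1-\chi(r/\ell)$. The equation gives $\int a^{ij}\partial_iw\,\partial_j\zeta_\ell=0$, and the left side tends to $-c$ as $\ell\to\infty$. Hence $c=0$ and $\nabla w\in L^2$.

Now test the equation with $\zeta_\ell(w-w_\ell)$, where $w_\ell$ is the mean of $w$ on $\{\ell<r<2\ell\}$. Poincaré's inequality gives
$$\int\zeta_\ell|\nabla w|^2\lesssim\int_{\ell<r<2\ell}|\nabla w|^2\to0 .$$

*Step 2: compactness.* Away from $\lambda=0$, (2.11) follows from (H4), the limiting absorption principle, the spectral theorem and elliptic regularity.

Suppose that (2.10) fails, or that (2.11) fails in every neighborhood of $0$. Set $(\sigma,\sigma')=(1-\kappa,\kappa)$ in the first case and $(\sigma,\sigma')=(s,s)$ in the second. There are then $v_j$ and $\lambda_j\to0$, with $\lambda_j=0$ in the first case, such that
$$\|\lambda_jv_j\|_{-\sigma}+\|\nabla v_j\|_{-\sigma}=1,\qquad\|(P-\lambda_j^2)v_j\|_{\sigma'}\to0 .$$
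In particular $\|Pv_j\|_{-\sigma}\to0$, and $\|\nabla^2v_j\|_{-\sigma}\lesssim1$ by (2.8). Note that $\sigma'-2<-\sigma$. Apply (2.9) to $\tilde v_j$, and then use (H1), (2.3) and (2.8):
$$1\lesssim\|(\Delta+\lambda_j^2)\tilde v_j\|_{\sigma'}\lesssim o(1)+\|\nabla v_j\|_{1,\sigma'-2}\lesssim o(1)+\|\nabla v_j\|_{\sigma'-2}.$$
By Rellich's theorem, a subsequence of $\nabla v_j$ converges in $L^2_{\sigma'-2}$ to some $\nabla w\neq0$. This $w$ satisfies the hypotheses of Step 1, a contradiction. ∎

**Remark 2.6.** Let $P=-\Delta$, let $\mathcal O$ be nontrapping, and put $\mathcal R=(P-\lambda^2)^{-1}$. With compactly supported cutoffs on both sides, $\mathcal R$ has norm $O(|\lambda|^{-1})$ at high frequencies [19, 26]. Then (H4) follows from (2.9) and the identities
$$\mathcal Rg=\chi R_0g+\mathcal R\big((1-\chi)g+[\Delta,\chi]R_0g\big),\qquad\chi\mathcal Rg=R_0\big(\chi g-[\Delta,\chi]\mathcal Rg\big).$$

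### 2.4 Energy estimates

All constants below are independent of $T$. Recall the standard estimate
$$\|\langle x\rangle^{-s}e^{it\sqrt{-\Delta}}g\|_{L^2(\mathbb R^{1+2})}\lesssim\|g\|.\tag{2.12}$$
By Plancherel's theorem it follows from the trace inequality $\|\hat g\|_{L^2(|\xi|=\lambda)}\lesssim\|g\|_s$, which is uniform in $\lambda>0$.

**Lemma 2.7.** *Let $\Box v=G_1+G_2$ on $[0,T]\times\mathbb R^2$, where $v,G_1,G_2$ vanish for $r\ge t+R_1$. If*
$$\|\partial v(0)\|\le1,\qquad\|G_1(t)\|\le\langle t\rangle^{-6/5},\qquad\|G_2(t)\|_s\le\langle t\rangle^{-7/10},$$
*then $\|\langle q\rangle^{1/6}\partial v(t)\|\lesssim1$. If $T=\infty$, then $v$ approaches a free wave in energy.*

*Proof.* Put $t_j=2^j-1$ and write $v=\sum_{j\ge0}v_j$. Here $v_j$ is generated by the source restricted to $[t_j,t_{j+1}]$, and $v_0$ also carries the initial data. The energy inequality and the dual of (2.12) give $\|\partial v_j(t)\|\lesssim2^{-j/5}$. This proves the last assertion.

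At time $t_{j+1}$, $v_j$ is supported in a disc of radius $O(2^j)$. So at that time
$$\|\partial_tv_j\|_{L^1}+2^{-j}\|v_j\|_{L^1}\lesssim2^j2^{-j/5}.$$
Where $t-r\ge C2^j$, with $C$ large, we can differentiate the kernel in Poisson's formula. This gives
$$|\partial v_j|\lesssim2^j2^{-j/5}t^{-1/2}(t-r)^{-3/2}.$$
On the rest of the support, $\langle q\rangle\lesssim2^j$. Hence $\|\langle q\rangle^{1/6}\partial v_j\|\lesssim2^{j/6-j/5}$, which is summable. ∎

**Lemma 2.8.** *Let $v,G_1,G_2$ be smooth with bounded support in $[0,T]\times\overline\Omega$, and let them vanish for $t\le1$. If $Bv=0$ and $\Box_Pv=G_1+G_2$, then*
$$\big\||\partial v|_{m,0}\big\|_{L^2_tL^2_{-s}}\lesssim\big\||G_1|_{m+M+2,0}\big\|_{L^1_tL^2}+\big\||G_2|_{m+M,0}\big\|_{L^2_tL^2_s}.$$

*Proof.* First let $G_1=0$. Extend $G_2$ past $T$, with compact support and comparable $H^{m+M}_tL^2_s$ norm. This does not change the forward solution on $[0,T]$. Take the Fourier–Laplace transform in time, apply (2.11) and Plancherel's theorem, and let $\operatorname{Im}\lambda\downarrow0$. This bounds $\partial\partial_t^jv$ for $j\le m$. The other derivatives follow from (2.8) and $Pv=G_2-v_{tt}$.

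In general, solve $\Box w=\tilde G_1$ on $\mathbb R^2$ with zero data. By (2.12), the first term on the right controls $|\partial w|_{m+M+2,0}$ in $L^2_tL^2_{-s}$. Let $\bar w(t)$ be the mean of $w$ over $\{r<2\}$, and put
$$w^\sharp=w-(1-\chi)(w-\bar w).$$
Then $Bw^\sharp=0$, and
$$\Box_Pw^\sharp-G_1=(P+\Delta)w-\Box_P\big((1-\chi)(w-\bar w)\big).$$
By (H1), Poincaré's inequality and $s-2\le-s$, the $L^2_s$ norm of the right side is $O(\||\partial w|_{2,0}\|_{-s})$. The corresponding bound holds for its derivatives. Apply the first case to $v-w^\sharp$. ∎

Let
$$\mathcal L=\Box_P-h^{\alpha\beta}(x,\partial u)\partial_\alpha\partial_\beta,\qquad\psi(q)=\int_{-\infty}^q\langle y\rangle^{-5/4}dy .$$
The function $\psi$ is bounded, and $\Phi^2=\psi'/\langle t\rangle$.

**Lemma 2.9.** *Suppose that $Bu=0$, $|\partial u|_1\lesssim\varepsilon_1\Phi$ and $[u]_1\lesssim\varepsilon_1\langle t\rangle^{-1}$. If $v$ is smooth with bounded support and $Bv=0$, then*
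$$\begin{aligned}\|\partial v(t)\|^2+\int_0^t\!\!\int_\Omega\psi'|\bar\partial v|^2\lesssim{}&\|\partial v(0)\|^2+\varepsilon_1\int_0^t\frac{\|\partial v(t')\|^2}{\langle t'\rangle}dt'\\&+\sup_{t'\le t}\Big|\int_0^{t'}\!\!\int_\Omega a_0e^\psi v_t\cdot\mathcal Lv\Big|.\end{aligned}$$

*Proof.* Put $e_0=\frac12(a_0|v_t|^2+a^{ij}\partial_iv\cdot\partial_jv)$. Then
$$a_0e^\psi v_t\cdot\Box_Pv=\partial_t(e^\psi e_0)-\partial_i(e^\psi a^{ij}v_t\cdot\partial_jv)+e^\psi\psi'\big(e_0+\omega_ia^{ij}v_t\cdot\partial_jv\big).$$
The last bracket equals $\frac12|\bar\partial v|^2+O(\langle x\rangle^{-2}|\partial v|^2)$, and $\psi'\langle x\rangle^{-2}\lesssim\langle t\rangle^{-5/4}$.

Put $k^{\alpha\beta}=a_0e^\psi h^{\alpha\beta}$. By symmetry,
$$\begin{aligned}v_t\cdot k^{\alpha\beta}\partial_\alpha\partial_\beta v={}&\partial_\alpha(v_t\cdot k^{\alpha\beta}\partial_\beta v)-\tfrac12\partial_t(\partial_\alpha v\cdot k^{\alpha\beta}\partial_\beta v)\\&-v_t\cdot(\partial_\alpha k^{\alpha\beta})\partial_\beta v+\tfrac12\partial_\alpha v\cdot(\partial_tk^{\alpha\beta})\partial_\beta v .\end{aligned}$$
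In $W$, apply (2.6) and $\partial_\alpha\psi=\psi'\xi_\alpha$ to the linear part of $h_\infty$. Estimate the remaining parts directly, as in Lemma 2.1. The second line is then bounded by a constant times
$$\varepsilon_1\big(\langle t\rangle^{-1}|\partial v|^2+\Phi|\bar\partial v||\partial v|\big)\lesssim\varepsilon_1\big(\langle t\rangle^{-1}|\partial v|^2+\psi'|\bar\partial v|^2\big).$$
Subtract the two identities and integrate. The fluxes through $\partial\Omega$ vanish by $Bv=0$ and (H3). Absorb the small terms, and remove the term with the integrable coefficient $\langle t\rangle^{-5/4}$ by Gronwall's inequality. ∎

## 3 Proof of Theorem 1.2

With $M$ from Lemma 2.5 and a large integer $K$, set
$$d=M+3,\qquad D=2d+1,\qquad N=KD+d,$$
$$N_0=\lfloor N/2\rfloor+D+2,\qquad N_1=N_0+2D+1 .$$
Fix $K$ so large that $L:=\lfloor(N-2-N_0)/D\rfloor\ge600(D+1)$. An operator of order at most $N$ contains at most $K$ fields $Z_i$.

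By (H3), $Bv=0$ is the conormal boundary condition for $\mathcal L$, so the standard local theory applies [13, 24, 17]. For small $\varepsilon$ there is a unique smooth solution on $[0,2]$, with $\||\partial u|_{N,0}\|\lesssim\varepsilon$. It continues as long as this norm stays bounded and $\partial u$ stays small.

Assume that the solution exists on $[0,T]$, $T\ge2$, and satisfies
$$|\partial u|_{N_0}\le\varepsilon_1\Phi,\qquad\text{where }\varepsilon_1=A\varepsilon,\quad A\ge1,\quad A^2\varepsilon\le1.\tag{3.1}$$
We shall prove that $|\partial u|_{N_0}\le C_1\varepsilon\Phi$ when $\varepsilon_1$ is small. All constants are independent of $A$, $T$ and $\varepsilon$.

Lemma 2.3 with $\eta=0$ gives $[u]_{\lfloor N/2\rfloor+1}\lesssim\varepsilon_1\langle t\rangle^{-1}$. So Lemma 2.9 applies, and (2.5) holds with $m=N$.

### 3.1 Control of high order energy

For $0\le k\le K$, define
$$E_k(t)=\big\||\partial u(t)|_{N,k}\big\|^2,\qquad\mathcal E_k(t)=\int_0^t\!\!\int_\Omega\psi'[u]_{N,k}^2,$$
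$$H_k=\sup_{t\le T}\frac{E_k(t)+\mathcal E_k(t)}{\langle t\rangle^{2\kappa}},\qquad\ell_k=\sup_{t\le T}\frac{\||\partial u|_{N-d,k}\|_{L^2([0,t];L^2_{-s})}}{\langle t\rangle^{\kappa}}.$$
Quantities with index $-1$ are zero. We prove by induction on $k$ that $H_k^{1/2}+\ell_k\lesssim\varepsilon$.

*Step 1: local energy.* By (2.5) and the Cauchy–Schwarz inequality on dyadic time intervals,
$$\int_0^t\big\||F|_{N-1,k}\big\|dt'\lesssim\varepsilon_1\int_0^t\Big(\langle t'\rangle^{-1}E_k^{1/2}+\langle t'\rangle^{-1/2}\big\|\sqrt{\psi'}[u]_{N,k}\big\|\Big)dt'\lesssim\varepsilon_1\langle t\rangle^\kappa H_k^{1/2}.$$
For $|J|\le k$, apply Lemma 2.8 to $\chi(t)Z^Ju$ with $m=N-d-D|J|$. Put the terms of (2.1) containing $F$ into $G_1$. Put $C_J$ and the errors from the time cutoff into $G_2$.

Since $M+2=d-1$, the derivatives of $F$ that occur have order at most $N-1$. Those of $C_J$ are bounded by $\langle x\rangle^{-2}|\partial u|_{N-d,k-1}$. The interval $[0,2]$ contributes $O(\varepsilon)$. Therefore
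$$\ell_k\lesssim\varepsilon+\ell_{k-1}+\varepsilon_1H_k^{1/2}.\tag{3.2}$$

*Step 2: fields that preserve the boundary condition.* Let $v=\partial_t^jZ^Ju$, where $|J|\le k$ and $j+D|J|\le N$. By (2.1) and (2.5),
$$\int_0^t\!\!\int_\Omega|v_t|\,|\mathcal Lv-\partial_t^jC_J|\lesssim\varepsilon_1\Big(\int_0^t\frac{E_k}{\langle t'\rangle}dt'+\mathcal E_k(t)\Big)\lesssim\varepsilon_1\langle t\rangle^{2\kappa}H_k .$$

It remains to estimate $\iint a_0e^\psi v_t\cdot\partial_t^jC_J$. The norm $\ell_k$ need not control $v_t$, so we first integrate by parts $l=\min(j,d)$ times in time.

- The factor coming from $v_t$ becomes $\partial_t(\partial_t^{j-l}Z^Ju)$. The operator $\partial_t^{j-l}Z^J$ has order at most $N-d$; when $j<d$, this holds because $KD=N-d$.
- The other factor is $O(\langle x\rangle^{-2}|\partial u|_{N-d,k-1})$, because $N-D+d+1=N-d$.

The space-time integral is thus $O(\langle t\rangle^{2\kappa}\ell_{k-1}\ell_k)$. Every endpoint term contains at least one time derivative of $Z^Ju$, so it is $O(\langle t\rangle^{2\kappa}(H_{k-1}H_k)^{1/2})$. Lemma 2.9 now gives
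$$\|\partial v(t)\|^2+\int_0^t\!\!\int_\Omega\psi'|\bar\partial v|^2\lesssim\langle t\rangle^{2\kappa}\Theta_k,\tag{3.3}$$
where
$$\Theta_k=\varepsilon^2+\varepsilon_1H_k+(H_{k-1}H_k)^{1/2}+\ell_{k-1}\ell_k .$$

*Step 3: spatial derivatives.* Apply (2.8) to $Pv=\Box_Pv-v_{tt}$, and induct on the number of spatial derivatives. This gives
$$E_k\lesssim\sum_{j+D|J|\le N,\ |J|\le k}\|\partial\partial_t^jZ^Ju\|^2+\big\||F|_{N-1,k}\big\|^2+E_{k-1}.$$
The middle term is $O(\varepsilon_1^2E_k)$ and can be absorbed. Since $H_{k-1}\le H_k$, we obtain
$$E_k(t)\lesssim\langle t\rangle^{2\kappa}\Theta_k .\tag{3.4}$$

*Step 4: good derivatives.* The part of $\mathcal E_k$ coming from $V$ is controlled by (3.4), because $\psi'\lesssim\langle t\rangle^{-5/4}$ there. In $W$, the terms with $\Gamma=Z^J$ are controlled by (3.3).

Let $\Gamma=\partial^IZ^J$ with $|I|\ge1$. Choose a smooth function $\zeta$ of $r/(t+6)$, equal to $0$ below $1/3$ and to $1$ above $1/2$. Since $|I|\ge1$, we have $|\Gamma u|\lesssim|\partial u|_{N,k}$. On the support of $\zeta$, the coefficients of $C_J$ and of $[P,\partial^I]$ are $O(\langle t\rangle^{-2})$. Hence
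$$|\mathcal L(\zeta\Gamma u)|\lesssim\langle t\rangle^{-1}|\partial u|_{N,k}+\varepsilon_1\Phi[u]_{N,k}.$$
The function $\zeta\Gamma u$ vanishes near $\partial\Omega$. Lemma 2.9 and (3.4) give
$$\int_0^t\!\!\int_W\psi'|\bar\partial\Gamma u|^2\lesssim\varepsilon^2+\int_0^t\frac{E_k}{\langle t'\rangle}dt'+\varepsilon_1\mathcal E_k(t)\lesssim\langle t\rangle^{2\kappa}\Theta_k .$$

We have shown that $H_k\lesssim\Theta_k$. By (3.2) and the induction hypothesis,
$$H_k\lesssim\varepsilon^2+\varepsilon_1H_k+\varepsilon H_k^{1/2}.$$
For small $\varepsilon_1$ this closes the induction. In particular,
$$\big\||\partial u(t)|_N\big\|\lesssim\varepsilon\langle t\rangle^\kappa .\tag{3.5}$$

### 3.2 Control of low order energy

*Step 1: decay of the nonlinearity.* By (3.5) and Sobolev embedding, $|\partial u|_{N-2}\lesssim\varepsilon\langle t\rangle^2\Phi$. Together with (3.1), this allows us to apply Lemma 2.4 to $w=(C\varepsilon_1)^{-1}\Gamma\partial u$, for every $\Gamma$ of order at most $N_0$.

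An operator of order at most $N_0+3D+3=N_1+D+2$ is a product of at most $3D+3$ fields with such a $\Gamma$. By the choice of $L$,
$$|\partial u|_{N_1+D+2}\lesssim\varepsilon_1\langle t\rangle^\eta\Phi,\qquad\eta=\tfrac1{100}.$$
Lemma 2.3 and (2.4) now give
$$|F|_{N_1}\lesssim\varepsilon_1^2\langle t\rangle^{4\eta-1}\langle q\rangle\Phi^2=\varepsilon_1^2\langle t\rangle^{4\eta-2}\langle q\rangle^{-1/4}.$$
Since $\varepsilon_1^2\le\varepsilon$ and $4\eta-\frac54<-\frac65$, it follows that
$$\big\||F(t)|_{N_1}\big\|\lesssim\varepsilon\langle t\rangle^{-6/5}.\tag{3.6}$$

*Step 2: the inner region.* Fix $t$. Summing over $\Gamma$ of order at most $m$, put
$$X_m=\sum_\Gamma\Big(\|\langle x\rangle^{\kappa-1}\partial\Gamma u\|_{L^2(V)}+\|\langle x\rangle^\kappa\nabla\partial\Gamma u\|_{L^2(V)}\Big),$$
$$Y_m=\big\||\partial u|_{m+D}\big\|_{L^2(V')}+\langle t\rangle\big\||F|_m\big\|.$$
We claim that
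$$\sup_V|\partial u|_{m-1}\lesssim X_m\lesssim\langle t\rangle^{\kappa-1}Y_m .\tag{3.7}$$

For the first inequality, use the embedding $H^1\subset L^{2/\kappa}$ near the boundary and on rescaled dyadic annuli. It bounds the $L^{2/\kappa}$ norm of $w=\partial\Gamma u$ on each piece by $CX_m$. Then apply
$$\sup|w|\lesssim\|w\|_{L^{2/\kappa}}+\|\nabla w\|_{H^1}$$
on sets of unit size.

For the second inequality, (2.2) and (2.7) give
$$\|\partial\partial_t\Gamma u\|_{L^2(V')}\lesssim\langle t\rangle^{-1}Y_m .\tag{3.8}$$
Let $\zeta_1$ be a smooth function of $r/(t+6)$ that equals $1$ on $V$ and vanishes outside $V'$. Functions of bounded support satisfy Hardy's inequality $\|w\|_{\kappa-1}\lesssim\|\nabla w\|_\kappa$. To see this, integrate by parts radially on $r\ge1$ and use Poincaré's inequality on $\Omega_2$. Apply it to $\zeta_1\partial_t\Gamma u$. Together with (3.8), this bounds all terms of $X_m$ in which $\partial\partial^I$ contains a time derivative.

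Only spatial derivatives of $v=Z^Ju$ remain. Put $l=m-D|J|$, and let $c$ be the mean of $v$ on the annulus $V'\setminus V$. Apply (2.8) and (2.10) to $v^\flat=\zeta_1(v-c)$, using Poincaré's inequality on that annulus:
$$\|\nabla v^\flat\|_{\kappa-1}+\|\nabla^2v^\flat\|_{l,\kappa}\lesssim\|\zeta_1Pv\|_{l,\kappa}+\langle t\rangle^{\kappa-1}Y_m .$$
Express $Pv$ by (2.1). By (3.8), the term $v_{tt}$ contributes $O(\langle t\rangle^{\kappa-1}Y_m)$, and so do the terms containing $F$. The contribution of $C_J$ is at most
$$C\big\|\langle x\rangle^{\kappa-2}|\partial u|_{m,|J|-1}\big\|_{L^2(V')}.$$
On $V'\setminus V$ this is bounded by $C\langle t\rangle^{\kappa-2}Y_m$. On $V$ it is bounded by terms of $X_m$ with fewer fields $Z_i$. Induction on $|J|$ proves (3.7).

*Step 3: a weighted energy without growth.* By (3.5)–(3.7),
$$X_{N_1}\lesssim\varepsilon\langle t\rangle^{2\kappa-1}=\varepsilon\langle t\rangle^{-11/12}.$$
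Let $\Gamma$ have order at most $N_1-1$. By (2.2), (2.3) and (3.6), we can write $\Box\widetilde{\Gamma u}=G_1+G_2$ on $\mathbb R^2$, where $\|G_1\|\lesssim\varepsilon\langle t\rangle^{-6/5}$ and
$$\|G_2\|_s\lesssim\big\||\partial u|_{N_1}\big\|_{s-2}\lesssim X_{N_1}+\varepsilon\langle t\rangle^{s-2+\kappa}\lesssim\varepsilon\langle t\rangle^{-11/12}.$$
Lemma 2.7 therefore yields
$$\big\|\langle q\rangle^{1/6}|\partial u(t)|_{N_1-1}\big\|\lesssim\varepsilon .\tag{3.9}$$

### 3.3 Global existence

Take $m=N_1-1-D=N_0+D$. By (3.6) and (3.9), $Y_m\lesssim\varepsilon\langle t\rangle^{-1/6}$. So (3.7) gives
$$|\partial u|_{N_0}\lesssim\varepsilon\langle t\rangle^{\kappa-7/6}=\varepsilon\langle t\rangle^{-9/8}\lesssim\varepsilon\Phi\qquad\text{in }V .$$

In $W$, let $w=\partial\Gamma u$, with $\Gamma$ of order at most $m$. By (2.2), (2.7), (3.6) and (3.9),
$$\|\langle q\rangle^{1/6}w\|_{L^2(W)}+\|\langle q\rangle^{7/6}\partial_rw\|_{L^2(W)}\lesssim\varepsilon .$$
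Integrating $\partial_r(\langle q\rangle^{4/3}|w|^2)$ inward from infinity gives
$$r\langle q\rangle^{4/3}\int_0^{2\pi}|w|^2d\theta\lesssim\varepsilon^2 .$$
Sobolev embedding on the circle costs one field $Z_1$. Hence
$$|\partial u|_{N_0}\lesssim\varepsilon\langle t\rangle^{-1/2}\langle q\rangle^{-2/3}\le\varepsilon\Phi\qquad\text{in }W .$$

Thus $|\partial u|_{N_0}\le C_1\varepsilon\Phi$, with $C_1$ independent of $A$. Choose $A\ge2C_1$ large enough that (3.1) holds on $[0,2]$, and then choose $\varepsilon_0$ small. By continuity, (3.1) and (3.5) hold throughout the interval of existence. The solution is therefore global and satisfies (1.4). The last assertion of Lemma 2.7, applied to $\tilde u$, gives the free wave $u^+$. ∎

## 4 Proof of Theorem 1.1

### 4.1 The membrane equation

We use the correspondence between the Chaplygin gas and relativistic membranes [3]. For a function $U(\tau,x)$, put
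$$\Lambda=(1-U_\tau^2+|\nabla U|^2)^{1/2},\qquad\mathcal M(U)=\partial_\tau(U_\tau/\Lambda)-\operatorname{div}(\nabla U/\Lambda).$$
The problem
$$\mathcal M(U)=0,\qquad\partial_\nu U|_{\partial\Omega}=0\tag{4.1}$$
has the static solution $U=\varphi$.

Let $\mathsf m=\operatorname{diag}(-1,1,1)$, and use $\mathsf m$ for scalar products and to raise indices. Then
$$-\Lambda\mathcal M(U)=G^{\alpha\beta}(\partial U)\partial_\alpha\partial_\beta U,\qquad G^{\alpha\beta}(p)=\mathsf m^{\alpha\beta}-\frac{p^\alpha p^\beta}{1+p\cdot p}.$$
Let $g_{ij}=\delta_{ij}+\varphi_i\varphi_j$ be the metric of the graph of $\varphi$. Linearizing the divergence form shows that $u=U-\varphi$ solves (1.3), with time variable $\tau$ and
$$P=-\rho_*^{-1}\partial_i(\rho_*g^{ij}\partial_j),\qquad h(x,p)=G(\partial\varphi+p)-G(\partial\varphi).$$
The function $f$ is the part of $G^{ij}(\partial\varphi+p)\varphi_{ij}$ of order at least two in $p$. On the boundary $\nu_ig^{ij}=\nu_j$, so $Bu=0$ is equivalent to $\partial_\nu u=0$.

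Make a linear change of $x$ that turns $g(\infty)$ into the identity, and divide $a_0$ and $a^{ij}$ by $\rho_*(\infty)$. Then (1.2) gives (H1), with $f_\infty=0$. Conditions (H2) and (H3) are geometric and can be checked in the original coordinates. We have
$$(1+p\cdot p)\,G^{\alpha\beta}(p)\xi_\alpha\xi_\beta=\xi\cdot\xi+(p\cdot p)(\xi\cdot\xi)-(p\cdot\xi)^2 .$$
The right side is unchanged when $p$ is replaced by $p+Y\xi$. Hence a covector $\xi$ that is null for $G((0,b))$ is null for $G((0,b)+Y\xi)$, which proves (H2). Also $\nu_iG^{i\beta}(p)p'_\beta=0$ whenever $\nu_ip_i=\nu_ip_i'=0$, which proves (H3).

### 4.2 The resolvent estimate

**Lemma 4.1.** *Under the assumptions of Theorem 1.1, this operator $P$ satisfies (H4).*

*Proof. Step 1: geometry.* The graph of $\varphi$ is minimal, so its Gauss curvature satisfies $K_g\le0$. By (1.2), $K_g\in S^{-6}$.

Since $\partial_\nu\varphi=0$, the inward unit conormal of the graph is $(\nu,0)$. Let $e$ be the unit tangent of its boundary curve, and let $e'\neq0$ be the horizontal part of $e$. Then $\langle D_e(\nu,0),e\rangle$ is $|e'|^2$ times the curvature of $\partial\mathcal O$, so it is positive.

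Let $y$ denote length along the normal geodesics, and $\vartheta$ arclength on the boundary. The length $H$ of the transverse Jacobi field satisfies
$$H_{yy}=-K_gH,\qquad H|_{y=0}=1,\qquad H_y|_{y=0}>0 .$$
Thus there are no focal points.

There are no cut points either. Otherwise a cut point nearest to the boundary would be the midpoint of a simple geodesic arc meeting the boundary orthogonally at both ends. This arc and a piece of the boundary would enclose a disc in $\Omega$. The Gauss–Bonnet formula would give $\int K_g+\int k_g=\pi$, where the geodesic curvature $k_g$ of the boundary piece is negative. This is impossible.

Hence $g=dy^2+H^2d\vartheta^2$ globally, and $1+y\approx\langle x\rangle$. Since $\int_0^\infty(1+y)|K_g|\,dy$ is uniformly bounded, the Jacobi equation gives $H\approx1+y$ and $H_y\approx1$. Its derivative in $\vartheta$ gives $|H_\vartheta|\lesssim1+y$ and $|H_{y\vartheta}|\lesssim1$. The function $\mu=H_y/H$ satisfies $\mu_y=-K_g-\mu^2$. Therefore
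$$\mu\approx\langle x\rangle^{-1},\qquad|\nabla\mu|\lesssim\langle x\rangle^{-2}.$$

*Step 2: a Morawetz multiplier.* In the rest of this proof, gradients refer to $g$. Integrals and divergences refer to the measure $\rho_*dx=\rho_*^2\,d\mathrm{vol}_g$, so that $P=-\operatorname{div}\nabla$. Put
$$\beta(y)=1-(1+y)^{-1/2},\qquad X=\beta\partial_y,\qquad\mathcal A=X+\tfrac12\operatorname{div}X .$$
The field $X$ vanishes on the boundary, so $\mathcal A$ is skew-symmetric. Moreover,
$$\operatorname{div}X=\beta'+\beta\mu+2X\log\rho_*=O(1),\qquad|\nabla\operatorname{div}X|\lesssim\langle x\rangle^{-2}.$$

Let $v$ lie in the domain of $P$, and let $(P-z)v=F_0$. Here $z=\lambda^2$, $0<\operatorname{Im}\lambda\le1$, and $|\operatorname{Re}\lambda|$ is large. Define
$$\mathcal N=\|\lambda v\|_{-s}+\|\nabla v\|_{-s},\qquad\mathcal Q=\|F_0\|_s\,\mathcal N+|\lambda|^{-1}\mathcal N^2 .$$
Integration by parts gives
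$$\operatorname{Re}\langle Pv,\mathcal Av\rangle=\int\big(\beta'|v_y|^2+\beta\mu|H^{-1}v_\vartheta|^2\big)+\tfrac12\operatorname{Re}\int\bar v\,\nabla\operatorname{div}X\cdot\nabla v .$$
The last integral and $\langle F_0,\mathcal Av\rangle$ are $O(\mathcal Q)$. Pairing the equation with $v$ gives
$$|\operatorname{Im}z|\,\|v\|^2\le|\langle F_0,v\rangle|,\qquad\|\nabla v\|^2\le|z|\,\|v\|^2+|\langle F_0,v\rangle| .$$
Since $\langle v,\mathcal Av\rangle$ is imaginary, it follows that
$$|\operatorname{Re}\langle zv,\mathcal Av\rangle|\lesssim|\operatorname{Im}z|\,\|v\|\,\|\nabla v\|\lesssim|\lambda|\,|\langle F_0,v\rangle|\lesssim\mathcal Q .$$
As $\beta'\approx\langle x\rangle^{-2s}\lesssim\mu$, we conclude that
$$\int\langle x\rangle^{-2s}\big(|v_y|^2+\beta|\nabla v|^2\big)\lesssim\mathcal Q .$$
Next pair the equation with $\beta(1+y)^{-2s}v$, and use $\operatorname{Re}z\ge|\lambda|^2/2$. This gives
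$$|\lambda|^2\int\langle x\rangle^{-2s}\beta|v|^2\lesssim\mathcal Q .$$

*Step 3: the degeneracy at the boundary.* Take $\ell=|\lambda|^{-2/3}$. On each normal geodesic,
$$\int_0^\ell|v|^2dy\lesssim\int_\ell^{2\ell}|v|^2dy+\ell^2\int_0^{2\ell}|v_y|^2dy .$$
Also $\beta\gtrsim\ell$ for $y\ge\ell$. Thus
$$\|v\|_{-s}^2\lesssim(\ell^{-1}|\lambda|^{-2}+\ell^2)\mathcal Q\lesssim|\lambda|^{-4/3}\mathcal Q .$$
Pairing the equation with $(1+y)^{-2s}v$ gives $\|\nabla v\|_{-s}\lesssim\|\lambda v\|_{-s}+\|F_0\|_s$. Consequently,
$$\mathcal N^2\lesssim|\lambda|^{2/3}\|F_0\|_s\,\mathcal N+|\lambda|^{-1/3}\mathcal N^2+\|F_0\|_s^2 .$$
For large $|\lambda|$ we obtain $\mathcal N\lesssim|\lambda|^{2/3}\|F_0\|_s$, which implies (H4). ∎

Theorem 1.2 therefore applies to (4.1). In particular, the static membrane $U=\varphi$ is itself asymptotically stable.

### 4.3 Global existence for the gas

When $U_\tau$ is small, change variables at fixed $x$ by
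$$t=\tau-U,\qquad\Psi=\tfrac12(\tau+U).\tag{4.2}$$
The inverse is $\tau=\Psi+t/2$, $U=\Psi-t/2$. Regard $\Psi$ as a function of $(t,x)$, and put $v=\nabla\Psi$ and $\rho=(2\Psi_t+|\nabla\Psi|^2)^{-1/2}$. Then the second equation of (1.1) holds identically. The chain rule gives
$$v=\frac{\nabla U}{1-U_\tau},\qquad\rho=\frac{1-U_\tau}{\Lambda},\tag{4.3}$$
and
$$\begin{aligned}(1-U_\tau)\big(\rho_t+\operatorname{div}(\rho v)\big)&=\partial_\tau\frac{1-U_\tau+|\nabla U|^2}{\Lambda}+\operatorname{div}\frac{(1-U_\tau)\nabla U}{\Lambda}\\&=(U_\tau-1)\mathcal M(U).\end{aligned}$$
Here the derivatives on the left are taken in the variables $(t,x)$, and those on the right in $(\tau,x)$. The boundary conditions agree by (4.3). So (4.1) is equivalent to (1.1) for potential flows, and $U=\varphi$ corresponds to $(\rho_*,v_*)$.

It remains to transfer the initial data. Enlarge $R$ so that $\overline{\mathcal O}\subset\{|x|<R\}$. The field $v_0-v_*$ is curl free and vanishes for $|x|\ge R$. Since $\Omega$ is an annulus, it equals $\nabla\psi_0$, with $\psi_0=0$ for $|x|\ge R$.

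For any fixed $T_0$ and small $\varepsilon$, the local theory for (1.1) [23] and finite propagation speed give a smooth irrotational solution on $[0,T_0]$. It differs from the steady flow by $O(\varepsilon)$ in Sobolev norms. Its potential is
$$\Psi=\varphi+\psi_0+\tfrac12\int_0^t(\rho^{-2}-|v|^2)\,dt' .$$

Put $\tau_1=1+\max_{|x|\le R}|\varphi|$. In the variables (4.2), the initial perturbation lies in $\{|x|\le R,\ |\tau|<\tau_1\}$. Since $g\ge\mathrm{Id}$, the perturbation stays in the cone $|x|\le R+\tau+\tau_1$. The part of this cone with $\tau\le\tau_1+1$ is bounded. Choose $T_0$, depending only on $\varphi$ and $R$, so that $t<T_0$ on that part.

We obtain data for $u=U-\varphi$ on the slice $\tau=\tau_1$, setting $u=0$ on the portion of the slice where $t<0$. This extension is smooth, because the slice meets $\{t=0\}$ only where $|x|>R$, and $u$ vanishes near such points. The data are compatible and have bounded support. They have size $O(\varepsilon)$ in the norm of Theorem 1.2, provided that $N$ in Theorem 1.1 is large enough.

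Theorem 1.2 continues $u$ to all $\tau\ge\tau_1$. The surface $\tau=\varphi(x)$ is spacelike for $-d\tau^2+g$, since $|\nabla\varphi|_g<1$. Hence $u=0$ on $\{\tau_1\le\tau\le\varphi(x)\}$, which lies in the domain of dependence of $\{\tau=\tau_1,\ \varphi\ge\tau_1\}$. So the continuation also agrees with the prescribed data on the part of $\{t=0\}$ where $\tau\ge\tau_1$.

By (1.4), $|U_\tau|\lesssim\varepsilon$. For each $x$, the map $\tau\mapsto t$ is therefore smoothly invertible, and $t\to\infty$ as $\tau\to\infty$. Formula (4.3) defines a smooth solution of (1.1) for all $t\ge0$. It is unique by the local theory.

On the support of $u$ we have $|x|\lesssim\langle\tau\rangle$, and so $\langle t\rangle\lesssim\langle\tau\rangle$. By (4.3), $|\rho-\rho_*|+|v-v_*|\lesssim|\partial u|$. Both decay estimates now follow from (1.4). ∎
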